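\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}

\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\OO}{\mathcal O}
\newcommand{\WW}{\mathcal W}
\newcommand{\rf}[1]{(\ref{#1})}

\begin{document}

\begin{center}
{\LARGE Even unimodular lattices with large decoding radius}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
For every $\varepsilon>0$ and every large $n$ divisible by 8, we construct an even unimodular lattice of rank $n$ which can be decoded from all errors of length at most $n^{1/2-\varepsilon}$. The construction and the decoder are deterministic and run in polynomial time. The exponent $1/2$ is best possible, and the Barnes--Wall lattices give $1/4$. Ducas and van Woerden asked for decodable lattices whose decoding radius and dual minimum are both near the Minkowski bound. Our lattices meet both requirements to within a factor $n^{\varepsilon}$.
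\end{abstract}

\tableofcontents

\section{Introduction}

Applications of lattices to communication and cryptography call for lattices which are dense and which can also be decoded. A family of lattices has {\it decoding radius} $\rho$ if a polynomial time algorithm recovers a lattice point from any rational vector within distance $\rho$ of it. Write $\lambda_1$ for the length of a shortest nonzero vector. For a lattice $L$ of rank $n$ and determinant 1, Minkowski's theorem shows that $\rho$ and $\lambda_1(L^*)$ are $O(\sqrt n)$. Up to constants, $\sqrt n/\rho$ is called the {\it decoding gap} and $\sqrt n/\lambda_1(L^*)$ the {\it dual gap}.

Ducas and van Woerden \cite{dvw} build an encryption scheme from any decodable lattice. Its security guarantee depends on both gaps, and they ask for lattices in which both are small. The Barnes--Wall lattices, with the decoder of \cite{mn}, have both gaps of order $n^{1/4}$. The lattices of \cite{dp,mp,bp} have decoding gap $O(\log n)$, but they are scaled sublattices of $\ZZ^n$ and their dual gap is $n^{1/2-o(1)}$. In every published family that we know, the product of the two gaps is at least $n^{1/2-o(1)}$.

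We prove that {\it for each $\varepsilon>0$ there are even unimodular lattices with decoding radius $n^{1/2-\varepsilon}$, in all large ranks $n$ divisible by 8} \rf{main}. Both gaps are then at most $n^\varepsilon$. The degree of the running time depends on $\varepsilon$, and we do not obtain polylogarithmic gaps.

The lattices are glued from copies of $E_8$ along a code $G$ and its dual, modulo a large prime power. Section 2 reduces decoding to two problems about $G$. The harder one is to recover a word of $G$ when every coordinate carries some real noise. The usual method is to pair with short vectors orthogonal to $G$, but here there are none. We use instead a large supply of short integer vectors whose pairings with a word of $G$ are the values of a polynomial over a Galois ring. Section 3 recovers such a polynomial from noisy values. Section 4 constructs the short vectors, and Section 5 assembles $G$. Two appendices contain the combinatorial lemmas. Earlier techniques are credited where they are used.

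\section{Unimodular lattices from codes modulo $Q$}

\begin{nota}\label{par}
Fix an integer $J\ge 3$ and put $e:=3J^2$. An integer $s\ge 2$, depending only on $J$, is chosen in \rf{machine}. Let $\ell$ be a large prime and $p\equiv 1 \pmod 4$ a prime with $\ell^s<p<2\ell^s$. Put
$$q:=p^e,\qquad Q:=p^J,\qquad \rho:=p^{(J-4)/2},\qquad K_j:=p^{J-j+2}\quad(1\le j\le J).$$
Implied constants may depend on $J$ and $s$, and all statements are for sufficiently large $\ell$. To {\it compute} means to compute deterministically in time polynomial in $p$ and the length of the input. The {\it weight} of a vector is its number of nonzero coordinates.
\end{nota}

\begin{nota}\label{pol}
Let $\OO:=\ZZ[\sqrt{-1}]$. Write $p=\pi\bar\pi$ and $\varpi:=\pi^J$, so that $\OO/\varpi\cong\OO/\bar\varpi\cong\ZZ/Q$. We embed $\ZZ/Q$ in the flat torus $\TT:=\CC/\OO$ by $g\mapsto g/\varpi$.

Let $E\subset\QQ^8$ be the standard $E_8$-lattice. A quarter turn in each of four coordinate planes makes it a free $\OO$-module of rank 4. Put $M:=\varpi E$ and $N:=\bar\varpi E$. Both are isometric to $\sqrt Q\,E$, and $M+N=E$, $M\cap N=QE$.
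\end{nota}

The pair $M,N$ is the analogue modulo $Q$ of a polarization in the sense of Griess \cite{griess}. The following gluing is of Turyn type. See \cite{queb}, and \cite{griess} for the binary repetition code.

\begin{de}\label{glue}
Let $G$ be a subgroup of $(\ZZ/Q)^b$ and $G^\perp$ its annihilator under the dot product. Let $G_1,G_2\le\ZZ^b$ be the preimages of $G,G^\perp$. Define
$$L(M,N,G):=\varpi^{-1}(N\otimes G_1+M\otimes G_2)\subset\QQ^{8b}.$$
\end{de}

\begin{prop}\label{unimod}
$L(M,N,G)$ is even and unimodular.
\end{prop}
\begin{proof}
Norms in $N\otimes G_1$ and in $M\otimes G_2$ lie in $2Q\ZZ$. Inner products between the two lie in $Q\ZZ$, since $G_1\cdot G_2\le Q\ZZ$. Division by $\varpi$ divides norms by $Q$, so the lattice is even.

The sum $N\otimes G_1+M\otimes G_2$ contains $QN^b+QM^b=QE^b$. We have $E/QE=N/QE\oplus M/QE$, with both summands free of rank 4 over $\ZZ/Q$. So the sum has order $|G|^4|G^\perp|^4=Q^{4b}$ modulo $QE^b$. It therefore has index $Q^{4b}$ in $E^b$ and determinant $Q^{8b}$.
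\end{proof}

\begin{de}\label{dec}
We call $G$ {\it decodable} if the following hold.

(D1) A word $g\in G$ can be computed from any point of $\TT^b$ within distance $\rho$ of $g/\varpi$.

(D2) Let $1\le j\le J$. If $v\in(\ZZ/Q)^b$ is divisible by $p^{j-1}$ and has weight at most $p^{J-j}$, then $v \bmod p^j$ can be computed from $v+G^\perp$.
\end{de}

\begin{prop}\label{reduce}
If $G$ is decodable, $L(M,N,G)$ has decoding radius at least an absolute constant times $\rho$.
\end{prop}
\begin{proof}
Put $\zeta:=\bar\varpi/\varpi$. A fixed $\OO$-basis of $E$ identifies the lattice, with bounded distortion, with four copies of
$$\Lambda:=\zeta\,\OO\otimes G_1+\OO\otimes G_2\subset\CC^b.$$
So it suffices to recover $\lambda\in\Lambda$ from $y$ when $|y-\lambda|\le\rho$.

We have $\lambda\equiv g/\varpi\pmod{\OO^b}$ for some $g\in G$, and (D1) finds $g$. Choose $\lambda_0\in\zeta G_1$ with $\lambda_0\equiv g/\varpi$. After subtracting $\lambda_0$ we may assume $\lambda\in\OO^b$. Since $\zeta\OO\cap\OO=\bar\varpi\OO$, the reduction of $\lambda$ modulo $\bar\varpi$ lies in $G^\perp$.

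Round $y$ to a nearest point $\lambda+v_1$ of $\OO^b$. Then $|v_1|\le2\rho$, and we know the coset of $v_1\bmod\bar\varpi$ modulo $G^\perp$. We now proceed level by level, as for the lattices of \cite{bs}.

Suppose that $v_j\in\bar\pi^{j-1}\OO^b$, that $|v_j|\le2^j\rho$, and that its coset is known. Its weight is at most $4^j\rho^2/p^{j-1}\le p^{J-j}$, so (D2) gives $v_j\bmod\bar\pi^j$. Subtract a shortest representative of this residue to obtain $v_{j+1}$. This at most doubles the length. Finally $|v_{J+1}|^2<Q$ and $v_{J+1}\in\bar\varpi\OO^b$, so $v_{J+1}=0$. We have found $v_1$, and hence $\lambda$.
\end{proof}

\section{Polynomials with noisy values}

\begin{nota}\label{ring}
Let $W_h$ denote Witt vectors of length $h$ (see \cite{serre}, Chapter II). The Galois ring $R:=W_J(\FF_q)$ equals $(\ZZ/Q)[\alpha]$, where $\alpha$ is a root of a monic polynomial $\chi$ of degree $e$ which is irreducible modulo $p$. The powers of $\alpha$ identify $R$ with $(\ZZ/Q)^e$ and give an embedding $\iota:R\to\TT^e$. We write $[x]\in R$ for the Teichm\"uller lift of $x\in\FF_q$.

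Let $S\subset\FF_q^*$ consist of the elements whose $e$ coordinates lie in $\{1,\dots,\ell^s\}$. Then $|S|\ge2^{-e}q$.
\end{nota}

We give the Witt coordinate $Y_i$ degree $p^i$. The $i$-th coordinate of a sum or difference is then homogeneous of degree $p^i$ in the coordinates of the two terms. In particular, translation does not raise the degree of a polynomial on $W_h$. Put $\Delta:=p^{e-J-3}$.

\begin{lem}\label{finite}
Let $1\le h\le J$ and $\WW:=W_h(\overline{\FF}_q)$. For $B\subset\WW$, let $Z(B)$ be the set of common zeros of the polynomials of degree at most $\Delta$ which vanish on $B$. For
$$B:=\{r\in W_h(\FF_q) : |\iota(p^{J-h}r)|\le2/p\},$$
the coordinate $Y_0$ takes at most $q^J$ values on $Z(B)$.
\end{lem}
\begin{proof}
For any sets $B',B''$ we have $Z(B')+Z(B'')\subset Z(B'+B'')$. To see this, take a polynomial vanishing on $B'+B''$ and translate it, first by elements of $B''$ and then by elements of $Z(B')$.

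Let $B_h$ be the sum of $h$ copies of $B$. The coordinates of $\iota(p^{J-h}r)$ lie in $\pi^{-h}\OO/\OO$, which has $O(p^{h-1})$ points within $2J/p$ of 0. Hence $|B_h|=O(q^{h-1})$. The number of monomials of degree at most $\Delta$ is at least
$$\left(\frac{\Delta}{Jp^{J-1}}\right)^h\ge J^{-J}q^hp^{-J(2J+2)}.$$
This exceeds $|B_h|$ because $e>J(2J+2)$. Therefore $Z(B_h)\ne\WW$.

Suppose that $Y_0$ is nonconstant on an irreducible component $C$ of $Z(B)$. Let $C_i$ be the Zariski closure of the sum of $i$ copies of $C$, with $C_0=\{0\}$. Each $C_i$ is irreducible. If $\dim C_{i+1}=\dim C_i$, then $C_{i+1}=C_i+c$ for all $c\in C$, so the group $U$ of translations preserving $C_i$ contains $C-C$. The group $Y_0(U)$ is then cofinite in $\overline{\FF}_q$, hence equal to it. The kernel of $Y_0$ is $p\WW$, so $U+p\WW=\WW$. Since $p^h\WW=0$, we get $U=\WW$ and $C_i=\WW$.

Thus the dimension increases until $\WW$ is reached, and $C_h=\WW$. This contradicts $C_h\subset Z(B_h)$. So $Y_0$ is constant on each component of $Z(B)$. By B\'ezout's inequality \cite{heintz}, a set defined by polynomials of total degree at most $\Delta$ in $h$ variables has at most $\Delta^h\le q^J$ components.
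\end{proof}

The next algorithm uses interpolation in one variable \cite{sudan} and in several variables \cite{cs}. The use of polynomials which vanish on all small errors also appears in \cite{ag}.

\begin{prop}\label{noisy}
Let $c\in R[X]$ have degree at most $K:=p^{J+2}$ and constant term 0. Suppose that we are given points $y(x)\in\TT^e$, for $x\in S$, such that
$$|y(x)-\iota(c([x]))|\le1/p$$
for at least three quarters of the $x$. Then $c$ can be computed.
\end{prop}
\begin{proof}
Call $x$ {\it bad} if the inequality fails. We find one $p$-adic digit of $c$ at a time. After subtracting the known digits, $c=p^{J-h}c'$ with $c'\in W_h(\FF_q)[X]$, and we must find $c'\bmod p$.

Write $c'([X])=\mathbf c=(c_0,\dots,c_{h-1})\in W_h(\FF_q[X])$. Multiplication by $[X]$ multiplies the $i$-th coordinate by $X^{p^i}$. By homogeneity of addition, $\deg c_i\le Kp^i$. Also $c_0=c'\bmod p$.

Give $X$ degree 1 and $Y_i$ degree $Kp^i$. Compute the space $\mathcal I$ of polynomials $F(X,Y)$ over $\FF_q$, of degree at most $|S|/2$, which vanish at every $(x,r)\in S\times W_h(\FF_q)$ with $|y(x)-\iota(p^{J-h}r)|\le1/p$. It has two properties.

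(a) If $F\in\mathcal I$, then $F(X,\mathbf c(X))=0$. Indeed, this polynomial has degree at most $|S|/2$ and at least $3|S|/4$ roots.

(b) Let $F_0(Y)$ be one of the polynomials defining $Z(B)$ in \rf{finite}, with coefficients in $\FF_q$. Then
$$F_0(Y-\mathbf c(X))\prod_{x\text{ bad}}(X-x)\in\mathcal I.$$
The required vanishing follows from the triangle inequality, and the degree is at most $K\Delta+|S|/4\le|S|/2$. Polynomials over $\FF_q$ suffice to define $Z(B)$, since $B\subset W_h(\FF_q)$.

Put $q':=q^{J+2}$. For each $\xi\in\FF_{q'}\setminus\FF_q$, enumerate the common zeros in $W_h(\FF_{q'})$ of the $F(\xi,Y)$, $F\in\mathcal I$. Let $A_\xi$ be the set of their coordinates $Y_0$. By (a) and (b),
$$c_0(\xi)\in A_\xi\subset c_0(\xi)+Y_0(Z(B)).$$
In particular $|A_\xi|\le q^J$, by \rf{finite}.

Compute a nonzero polynomial $F_1(X,Y_0)$ vanishing on all $\{\xi\}\times A_\xi$, of degree at most $(q'-q)/2$ in $X$ and at most $2q^J$ in $Y_0$. One exists by counting coefficients. Then $F_1(X,c_0(X))$ has $q'-q$ roots and smaller degree, so it is zero. The Roth--Ruckenstein algorithm \cite{roth} lists all roots of $F_1$ in $\FF_{q'}[X]$ of degree at most $K$.

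Select a root whose value at every $\xi$ lies in $A_\xi$. Its difference from $c_0$ takes at most $q^J$ values at $q'-q>Kq^J$ points, so it is constant. Since $c_0(0)=0$, this determines $c_0$.
\end{proof}

\section{Short vectors which evaluate powers}

\begin{nota}
A {\it measure} on a finite set is a function with values in $\FF_q$. Its {\it image} under a map is obtained by summing over fibres.
\end{nota}

This section is devoted to the following result.

\begin{prop}\label{tables}
One can compute a set $I$, vectors $\phi(x)\in\{0,1\}^I$ for $x\in S$, and an integer matrix $H$ with columns indexed by $I$, such that the following hold.

(i) $|I|\le p^{J+7}$. Each $\phi(x)$ has weight at most $p^3$. Each coordinate equals 1 for at most $p^{-J-2}|S|$ of the $x$.

(ii) For $1\le j\le J$ and $0\le i<7K_j$, one can compute $\tau_{j,i}\in R^I$ such that $\tau_{j,i}\cdot\phi(x)\equiv[x]^i\pmod{p^j}$ for all $x\in S$.

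(iii) $H\phi(x)=0$ for all $x$. Each column of $H$ has weight at most $p$, and $H$ has at most $p^{J+8}$ rows.

(iv) Let $v\in\FF_q^I$ have weight $w\le p^J$. From $Hv$ one can compute $v'$ such that $v=v'+\sum_x\mu(x)\phi(x)$ for some measure $\mu$ on $S$ of weight $O(w)$.
\end{prop}

We first write each power as a sum of functions with small range. The reduction to several variables of low degree is taken from \cite{ku}.

\begin{de}\label{keys}
Choose affine functions $\theta_0,\dots,\theta_{J+1}$ of the $e$ integer coordinates of $x\in S$, with coefficients in $\ZZ/Q$. For $1\le j\le J$, put $r:=J-j+3$ and $d:=\lfloor p/(re)\rfloor$. For $0\le l<r$, let $F_l$ be the polynomial over $\ZZ/Q$ of degree less than $e$ with $F_l(\alpha)=[x]^{d^l}$. For $z\in\{0,\dots,p-1\}$, put
$$y_l:=F_l(z)+\theta_l(x)\chi(z)\in\ZZ/Q.$$
A {\it key} of level $j$ is specified by $z$ and by a set of $j-1$ positions among the base $p$ digits of the $y_l$, other than the lowest digits. Its value at $x$ consists of the lowest digits of all the $y_l$, together with the selected digits.

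There are $O(p)$ keys. We regard their values as integers in $[0,p^{J+2})$.
\end{de}

\begin{lem}\label{local}
For $0\le i<7K_j$, the function $x\mapsto[x]^i\bmod p^j$ is a sum of functions, each of which depends on just one key.
\end{lem}
\begin{proof}
Since $d^r\ge7K_j$, we may write $i=\sum_{l<r}i_ld^l$ with $0\le i_l<d$. The polynomial $\prod_l(F_l+\theta_l(x)\chi)^{i_l}$ has degree less than $p$ and takes the value $[x]^i$ at $\alpha$. Lagrange interpolation at $0,\dots,p-1$ expresses $[x]^i$ as an $R$-linear combination, with coefficients independent of $x$, of the products $\prod_ly_l^{i_l}$.

Expand each $y_l$ in base $p$. A term of the product involving $j$ or more of the higher digits is divisible by $p^j$. Each other term depends on one key.
\end{proof}

\begin{nota}\label{machine}
Put $\FF:=\FF_\ell$, $k_0:=es$ and $a:=(J+3)s$. Base $\ell$ expansion identifies $S$ with $\FF^{k_0}$.

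Consider a machine with state $\sigma\in\FF^{k_1}$ and instructions
$$\sigma\mapsto\sigma+\psi(\xi(\sigma)),$$
where $\xi$ is a linear form and $\psi:\FF\to\FF^{k_1}$ is arbitrary. Such instructions can read, clear and write a binary digit of a register. They can also evaluate a Boolean gate on two registers holding bits, using $\xi=\sigma_1+2\sigma_2$.

A key is obtained from $x$ by base conversions, ring operations and exponentiations in $R$. So it is computed by a sequence of $(\log p)^{O(1)}$ Boolean gates on at most $C\log p$ bits, with $C$ depending only on $J$. One register holds about $(\log_2p)/s$ bits. Hence there is a program of $p(\log p)^{O(1)}$ instructions with these properties: it starts from $(x,0)$; it never changes $x$; and it holds each key at some moment, written as $(J+2)s+1$ digits in base $\ell$. Moreover $k_1/s$ is bounded in terms of $J$ alone.

Let $D$ be least such that $k:=a+Ds+2>k_0+k_1$. Then $D$ is bounded in terms of $J$ alone. We choose $s$ larger than this bound, so that $\ell^D<p$.
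\end{nota}

\begin{nota}\label{polar}
Let $P_m$ be the space of polynomials in $\FF[z]$ of degree less than $m$, where $m\le k$. For $y\in\FF$, the polar derivative $P_m\to P_{m-1}$ is
$$f\mapsto(m-1)f-(z-y)f'.$$
Let $T_y:P_m\to P_{m-s}$ be the composite of $s$ polar derivatives at $y$. These operators commute, since on binary forms they are derivatives in constant directions. For a multiset $u$ of elements of $\FF$, put $T_u:=\prod_{y\in u}T_y$.

The polar derivative multiplies $(z-y)^i$ by $m-1-i$. This gives three facts.

(a) $T_y$ is onto, and its kernel consists of the multiples of $(z-y)^{m-s}$.

(b) If $T_u:P_m\to P_a$ and $u=\{y,\dots,y\}$, then $T_uf$ determines $f\bmod(z-y)^a$.

(c) Every $T_u:P_m\to P_a$ is bijective on the subspace $P_a$.
\end{nota}

\begin{de}\label{walk}
We simulate the machine by a sequence of polynomials $f_t=f_t(x)$. Start with
$$f_0=f_1:=x_{k_0}+x_1z+\dots+x_{k_0-1}z^{k_0-1},$$
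where $f_0$ is regarded in $P_{k_0}$ and $f_t$ in $P_k$ for $t\ge1$. Each {\it step} has the form
$$f_{t+1}=f_t+\psi_t(f_t\bmod\omega_t),$$
where $\omega_t=z(z-y_t)$ with $y_t\ne0$, and $\psi_t:P_2\to P_k$ is any map. We set $\omega_0:=1$ and $\psi_0:=0$.

Step 1 moves the constant term to the coefficient of $z^{k_0}$. After that, the constant term serves as scratch space. A linear form $\xi$ in the other coefficients is a combination of the $f(y)-f(0)$, $1\le y<k$. So $k-1$ steps accumulate $\xi(f)$ in the constant term. One more step clears that term and adds $\psi(\xi(f))$ to $f$, for any prescribed $\psi:\FF\to zP_{k-1}$.

Choose affine functions $A_1,\dots,A_{k-1}$ on $\FF^{k_1}$, such that the values $A_i(\sigma)$ for $i>k_0$ determine $\sigma$. With the operations just described, do the following.

(a) Set the coefficient of $z^i$ to $A_i(x,0)$, one $i$ at a time, beginning with those $i>k_0$.

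(b) Run the program, keeping the coefficient of $z^i$ equal to $A_i(\sigma)$.

(c) Whenever the machine holds a new key, write its digits one at a time over the coefficients of $z,\dots,z^{(J+2)s+1}$. Then restore these coefficients one at a time.

There are $p(\log p)^{O(1)}$ steps, and each key is determined by $f_t\bmod z^a$ for some $t$.
\end{de}

\begin{de}\label{cells}
Write $f_t=\omega_t\hat f_t+\bar f_t$ by division with remainder. A {\it block} is a pair $(t,u)$, where $u$ is a multiset in $\FF$ of size $D$ if $t\ge1$, and of size $(k_0-a)/s$ if $t=0$. Thus $T_u\hat f_t\in P_a$.

Let $I$ be the set of quadruples $(t,u,\bar f,f)$, where $(t,u)$ is a block, $\bar f$ is a remainder modulo $\omega_t$ and $f\in P_a$. The vector $\phi(x)$ has a single 1 in each block, in position $(t,u,\bar f_t(x),T_u\hat f_t(x))$.
\end{de}

\begin{proof}[Proof of \rf{tables}]
(i) There are at most $p^3$ blocks, each of size at most $\ell^{a+2}\le p^{J+4}$. It remains to choose the $\theta_l$ and $A_i$ so that no coordinate is used too often. Choose them at random. The condition on the $A_i$ in \rf{walk} holds with probability $1-o(1)$. The coefficients of $z,z^2,\dots$ prescribed there, and the $\omega_t$, make sense whether or not it holds.

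For $x\ne x'$, the vectors $(\theta_l(x))_l$ and $(\theta_l(x'))_l$ are independent and uniform. As $\chi(z)$ is a unit, the values of a key at different $x$ are uniform and pairwise independent. Given the $\theta_l$, the vectors $(A_i(\sigma(x)))_i$ are also uniform and pairwise independent, because the state $\sigma(x)$ contains $x$.

For $t=0$, the element $T_u\hat f_0(x)$ is uniform when $x$ is. Let $t\ge1$. Each nonconstant coefficient of $f_t$ is of one of three kinds: {\it random}, namely $A_i(\sigma)$; {\it plain}, namely a digit of $x$ in phase (a) or of a key in phase (c); or zero. The last kind occurs only in degrees at least $k_0$. For random $x$ and random $\theta_l$, the distribution of the plain coefficients is at most $\ell$ times the uniform distribution.

The linear map $f_t\mapsto T_u\hat f_t$ ignores the constant term. By \rf{polar}(c), it maps the span of $z^2,\dots,z^{a+1}$ onto $P_a$. Let $U$ be the image of the span of the random positions. The plain positions then map onto $P_a/U$. So a given value of $T_u\hat f_t(x)$ has probability at most $\ell\cdot|P_a/U|^{-1}|U|^{-1}=\ell^{1-a}$.

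By pairwise independence and Chebyshev's inequality, that value occurs for more than $2\ell^{1-a}|S|$ of the $x$ with probability at most $\ell^a/|S|$. The sum over all blocks and values is at most $p^3\ell^{2a}/|S|=o(1)$. Finally, $2\ell^{1-a}\le p^{-J-2}$. The choices involve only $O(\log p)$ bits, so we find a suitable one by trying them all.

(ii) By \rf{polar}(b), a position in block $(t,\{y,\dots,y\})$ determines both $f_t$ and $f_{t+1}$ modulo $(z-y)^a$. In particular, each key is a function of the position of the 1 in some block. Now use \rf{local}.

(iii) Let $v\in\FF_q^I$. For fixed $t$ and $\bar f$, its coordinates form a family of measures $\nu_u$ on $P_a$. The rows of $H$ of the first kind compute the measures
$$T_{y'}\nu_{u'+y}-T_y\nu_{u'+y'}\qquad(y\ne y'),$$
where $u'+y$ is the multiset $u'$ with $y$ adjoined. For each $y$, the blocks $(t,\{y,\dots,y\})$ and $(t+1,\{y,\dots,y\})$ both map to the possible values of $f_{t+1}\bmod(z-y)^a$. The rows of the second kind compute the difference of the two images of $v$.

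All these rows are integer vectors which annihilate every $\phi(x)$. A column has weight at most $D\ell+2\le p$. We omit zero rows.

(iv) Apply \rf{multi} for each $t$ and $\bar f$. This computes $v''$ such that, on the blocks with index $t$, the vector $v-v''$ consists of the images of a single unknown measure $\mu_t$ of weight $O(w)$. Here $\mu_0$ is a measure on $P_{k_0}$, which we identify with $S$, and $\mu_t$ is a measure on $P_k$ for $t\ge1$.

Let $\delta_t$ be $\mu_{t+1}$ minus the image of $\mu_t$ under step $t$. It has weight $O(w)$. The rows of the second kind, applied to $v-v''$, give its images modulo all $(z-y)^a$. By \rf{recover}, we can compute $\delta_t$. By induction, each $\mu_t$ is a known measure plus the image of $\mu_0$ under $x\mapsto f_t(x)$. This proves (iv), with $\mu=\mu_0$.
\end{proof}

\section{A decodable code}

We use two standard Reed--Solomon algorithms \cite{roth}. A polynomial of degree less than $K$ over $\FF_q$ can be computed from its values at $m$ points if at most $(m-K)/2$ of them are wrong. A measure $\mu$ on $\FF_q^*$ of weight at most $K/2$ can be computed from $K$ consecutive power sums $\sum_\xi\mu(\xi)\xi^i$.

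\begin{de}\label{code}
Let $b$ be an integer such that $b_0:=\lceil b/e\rceil$ lies between $p^{J+8}$ and $p^{J+9}$. Choose $I'\subset\FF_q^*$ of size $b_0-|I|$. Label the rows $H_\xi$ of $H$ by distinct elements $\xi\in\FF_q^*$.

For $1\le j\le J$, we say that $i$ has {\it level} $j$ if $K_j\le i<4K_j$. For such $i$, define
$$\beta_i:=\begin{cases}0&\text{if } K_j\le i<2K_j,\\ \sum_\xi[\xi]^iH_\xi&\text{if } 2K_j\le i<3K_j,\\ \tau_{j,i}&\text{if } 3K_j\le i<4K_j,\end{cases}$$
$$\gamma_i:=p^{J-j}\bigl(\beta_i+p\,\tau_{j,i+3K_j},\ ([\xi]^i)_{\xi\in I'}\bigr)\in R^I\times R^{I'}.$$
Regard the $R$-span of all the $\gamma_i$ as a subgroup of $(\ZZ/Q)^{eb_0}$. Delete $eb_0-b$ of the $e$ coordinates belonging to one position of $I'$. The result is our code $G\le(\ZZ/Q)^b$.
\end{de}

The term $p\,\tau_{j,i+3K_j}$ lets us read the coefficient of $\gamma_i$ in (D1). Its extra factor $p$ makes it disappear in (D2).

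\begin{lem}\label{d1}
$G$ satisfies (D1).
\end{lem}
\begin{proof}
Let $g=\sum_ic_i\gamma_i$ with $c_i\in R$, and let $g_I$ be its part on $I$. By \rf{tables}(ii,iii), $g_I\cdot\phi(x)=c([x])$, where
$$c(X)=\sum_{j=1}^Jp^{J-j}\Bigl(\sum_{3K_j\le i<4K_j}c_iX^i+p\sum_{K_j\le i<4K_j}c_iX^{i+3K_j}\Bigr).$$
All exponents here are distinct, positive and less than $p^{J+2}$.

Pair the received word with the integer vector $\phi(x)$. This gives a point $y(x)\in\TT^e$. By Cauchy--Schwarz and \rf{tables}(i), the mean of $|y(x)-\iota(c([x]))|^2$ over $S$ is at most
$$p^3\cdot p^{-J-2}\rho^2=p^{-3}.$$
So the error exceeds $1/p$ for at most $|S|/p$ of the $x$, and \rf{noisy} computes $c$. For $i$ of level $j$, the coefficient of $X^{i+3K_j}$ gives $c_i\bmod p^{j-1}$.

After a subtraction, we may assume $c_i=p^{j-1}c_i'$. Then $g$ depends only on the $c_i'\bmod p$, and its entry at $\xi\in I'$ is $p^{J-1}\sum_ic_i'[\xi]^i$. Distinct points of $\pi^{-1}\OO/\OO$ are at distance at least $p^{-1/2}$. Hence rounding gives $\sum_ic_i'\xi^i\in\FF_q$ correctly at all but $4p\rho^2+1$ points of $I'$, counting the truncated position. This polynomial has degree less than $4p^{J+1}$, while $|I'|\ge p^{J+8}/2$. Reed--Solomon decoding finds it.
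\end{proof}

\begin{lem}\label{d2}
$G$ satisfies (D2).
\end{lem}
\begin{proof}
Extend $v$ by zeros on the deleted coordinates. Regard it as an element of $R^I\times R^{I'}$ by using the basis of $R$ which is trace dual to the powers of $\alpha$. The dot product with $g$ then becomes $\mathrm{Tr}(g\cdot v)$. The trace form is nondegenerate, so $v+G^\perp$ determines every $\gamma_i\cdot v\in R$.

Let $(u,u')\in\FF_q^I\times\FF_q^{I'}$ be $v/p^{j-1}$ reduced modulo $p$. Its weight is at most $K_j/p^2$. For $i$ of level $j$, the element $\gamma_i\cdot v$ determines
$$\beta_i\cdot u+\sum_{\xi\in I'}u'_\xi\,\xi^i\in\FF_q.$$
The first $K_j$ values of $i$ give consecutive power sums of $u'$, so they give $u'$. The next $K_j$ values then give $Hu$, which has weight at most $K_j/p$.

By \rf{tables}(iv), $u$ is a known vector plus $\sum_x\mu(x)\phi(x)$, where $\mu$ has weight $O(K_j/p^2)$. The last $K_j$ values of $i$ now give the power sums $\sum_x\mu(x)x^i$. From these we compute $\mu$, and hence $u$.
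\end{proof}

\begin{thm}\label{main}
For each $\varepsilon>0$ there are two deterministic polynomial time algorithms with the following properties. Given a sufficiently large $n$ divisible by 8, in unary, the first produces a basis of an even unimodular lattice $L_n\subset\QQ^n$. Given $y\in\QQ^n$ within distance $n^{1/2-\varepsilon}$ of a point of $L_n$, the second returns that point.
\end{thm}
\begin{proof}
Choose $J\ge3$ with $\frac{J-4}{2(J+9)}>\frac12-\varepsilon$, and put $b:=n/8$. By Bertrand's postulate and the prime number theorem for progressions, we can choose $\ell$ and $p$ as in \rf{par}, with $p$ within a constant factor of $n^{1/(J+17/2)}$. Then \rf{code} applies.

Let $L_n:=L(M,N,G)$. It is even and unimodular by \rf{unimod}. By \rf{reduce}, \rf{d1} and \rf{d2}, its decoding radius is at least a constant times $p^{(J-4)/2}$. This exceeds $n^{1/2-\varepsilon}$ for large $n$.
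\end{proof}

\section{Some consequences}

\begin{coro}
$L_n$ has minimum norm at least $4n^{1-2\varepsilon}$. Its decoding gap and dual gap are at most $n^\varepsilon$.
\end{coro}
\begin{proof}
If a nonzero vector had length at most $2n^{1/2-\varepsilon}$, the decoder would have to return two answers at half of that vector. Also $L_n^*=L_n$.
\end{proof}

\begin{rem}
Each $L_n$ is an $\OO$-module, so the alternating form $(\sqrt{-1}\,x,y)$ is unimodular on it. Thus the $L_n$ are also symplectic lattices, of the kind used for the quantum codes of \cite{gkp}.
\end{rem}

\begin{rem}
The algorithms enumerate sets whose size is a high power of $n$, and they are not practical. It remains open whether both gaps can be polylogarithmic, or bounded, with a polynomial time decoder.
\end{rem}

\section{Appendix: collisions of polynomials}

\begin{nota}
We keep \rf{machine} and \rf{polar}. Put $w_0:=\ell^{a-2s-1}$ and $\eta:=\ell^{-1/(k+2)}$. Note that $p^J=o(w_0)$.
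\end{nota}

The next lemma is a case of the theorem of Kalev and Ta-Shma \cite{kt}. We include a proof by their method.

\begin{lem}\label{kt}
Let $a-2s\le r\le k$, and let $X\subset P_k$ have size at most $w_0$. Call $(f,y)\in X\times\FF$ a {\rm collision} if $f\equiv g\pmod{(z-y)^r}$ for some other $g\in X$. There are at most $\eta\ell|X|$ collisions.
\end{lem}
\begin{proof}
There are at most $\ell^r$ points $(y,f(y),f'(y),\dots,f^{(r-1)}(y))$ with $f\in X$. So some nonzero polynomial $F_0(z,Y_0,\dots,Y_{r-1})$, of degree at most $\lceil\ell^{r/(r+1)}\rceil$ in each variable, vanishes on all of them. Let $F_{i+1}$ be the derivative of $F_i$ with respect to the last variable $Y_j$ which occurs in it. These polynomials are nonzero, and the sequence ends with a polynomial in $z$ alone.

Write $F_i[f]:=F_i(z,f,\dots,f^{(r-1)})$. Its degree is $O(\ell^{r/(r+1)})$, hence at most $\eta\ell/2$. In particular $F_0[f]=0$ for $f\in X$. Let $i(f)$ be least with $F_{i(f)+1}[f]\ne0$. Call $(f,y)$ {\it regular} if $y$ is not a root of this polynomial. At most $\eta\ell|X|/2$ pairs are irregular. So it suffices to show that two regular pairs $(f,y)$ and $(g,y)$ do not collide.

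Suppose they do, with $i:=i(f)\le i(g)$. Let $g-f$ have order $h$ at $y$, so $r\le h<k$. Let $Y_j$ be the last variable in $F_i$. By Taylor expansion,
$$0=F_i[g]-F_i[f]=F_{i+1}[f]\,(g-f)^{(j)}+(\text{terms of order greater than }h-j).$$
The first term on the right has order exactly $h-j$, a contradiction.
\end{proof}

\begin{lem}\label{recover}
A measure $\nu$ on $P_k$ of weight at most $w_0/2$ can be computed from its images modulo $(z-y)^a$, for $y\in\FF$.
\end{lem}
\begin{proof}
For $f\in P_k$, look up the class of $f$ in each of the $\ell$ images. Let $\nu'(f)$ be the value found more than $\ell/2$ times, or 0 if there is none. Let $X$ be the support of $\nu$.

If $\nu'(f)\ne\nu(f)$, then $f$ collides with another element of $X$ for at least $\ell/2$ values of $y$. Apply \rf{kt} to the union of $X$ with at most $|X|$ such $f$. It follows that $\nu-\nu'$ has weight at most $4\eta|X|$. Repeat with $\nu-\nu'$.
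\end{proof}

\section{Appendix: about compatible measures}

Tables of signed weights with matching images were introduced in \cite{dkrs}. Hair and Sahai \cite{hs} combine them with \cite{kt}, and follow unique matches to extract an assignment from a sparse table. We use a matching argument of that kind. We need a decomposition of the entire table, together with an algorithm when the images fail to match. The algorithm first locates a small set of possible errors, as in \cite{vid}.

\begin{lem}\label{lift}
Let $a+s\le m\le k$. Let $\nu=(\nu_y)_{y\in\FF}$ be measures on $P_{m-s}$ of total weight $w=O(p^J)$. Put
$$\partial\nu:=(T_{y'}\nu_y-T_y\nu_{y'})_{y\ne y'}.$$
From $\partial\nu$ one can compute $\nu'$ such that $\nu_y-\nu'_y=T_y\mu$ for all $y$, where $\mu$ is a measure on $P_m$ of weight $O(w)$.
\end{lem}
\begin{proof}
An {\it entry} is a pair $(y,f)$ with $f\in P_{m-s}$. For $y'\ne y$, its {\it check at $y'$} is $(\{y,y'\},T_{y'}f)$. Up to sign, the coordinates of $\partial\nu$ are indexed by checks. We apply \rf{kt} separately to the entries with each first coordinate. By \rf{polar}(a), it bounds collisions under $T_{y'}$ on both $P_{m-s}$ and $P_{m-2s}$.

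Let $\Omega$ be a set of entries. A check is {\it $\Omega$-marked} if $\partial\nu$ is nonzero there or if it belongs to an entry of $\Omega$. Let $\Omega^+\supset\Omega$ be the set of entries with at least $\ell/20$ marked checks. There are at most $\ell(w+|\Omega|)$ marked checks, and apart from collisions each belongs to at most two entries of a given set. So every subset of $\Omega^+$ of size at most $w_0$ has size at most $2(w+|\Omega|)/(1/20-\eta)$. Hence $|\Omega^+|=O(w)$ whenever $|\Omega|=O(w)$.

\smallskip
{\it Claim.} Let $\lambda$ be a family with $\partial\lambda=\partial\nu$. Let $X$ be its support outside $\Omega$, and assume $|X|\le w_0$. Suppose that more than $200\eta|X|$ entries of $X$ lie outside $\Omega^{++}$. Then subtracting the images of a suitable measure of weight 1 on $P_m$ lowers $|X|$ by at least $\ell/2$.
\smallskip

Call $(y,f,y')$, with $(y,f)\in X$, {\it clean} if its check is not $\Omega$-marked and belongs to exactly two entries of $X$, namely $(y,f)$ and a {\it partner} $(y',f')$. Then $\lambda$ has the same value on both. Passing to the partner is an involution on clean triples. If an unmarked triple is not clean, then either it is a collision, or it is alone on its side of the check and the other side contains a collision. So at most $2\eta\ell|X|$ unmarked triples are not clean.

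Call $(y,f,y',y'')$ {\it good} if the triples $(y,f,y')$, $(y,f,y'')$ and $(y',f',y'')$ are clean, and the last two have the same partner $(y'',f'')$. We count the quadruples which fail for some reason other than a marked check or a repetition among $y,y',y''$. By the involution, at most $6\eta\ell^2|X|$ fail because a triple is not clean. If all three are clean but the two partners differ, these partners have the same image under $T_yT_{y'}$, namely $T_{y'}T_{y''}f$. Two applications of \rf{kt} bound the number of these quadruples by $2\eta\ell^2|X|$.

Hence some $(y,f)\in X\setminus\Omega^{++}$ has at most $\ell^2/25$ failures of these kinds. Fewer than $\ell/20$ of its checks are $\Omega^+$-marked. A partner at any of its other checks lies outside $\Omega^+$, and so has fewer than $\ell/20$ checks which are $\Omega$-marked. The proportion of pairs $(y',y'')$ which are not good is therefore at most
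$$\frac1{25}+\frac3{20}+\frac3\ell<\frac14.$$
Fix $y'$ for which at least $3\ell/4$ values of $y''$ are good.

By \rf{polar}(a), the kernels of $T_y$ and $T_{y'}$ meet trivially, on $P_m$ and on $P_{m-s}$. So $T_{y'}$ maps the kernel of $T_y$ in $P_m$ onto its kernel in $P_{m-s}$, both being of dimension $s$. Since $T_{y'}f=T_yf'$, there is $g\in P_m$ with $T_yg=f$ and $T_{y'}g=f'$. For good $y''$, the polynomial $T_{y''}g-f''$ is killed by both $T_y$ and $T_{y'}$, so it is zero. Subtract the images of the measure with value $\lambda_y(f)$ at $g$. This removes at least $3\ell/4$ entries of $X$ and adds at most $\ell/4$. The claim is proved.

\smallskip
Let $w(\Omega)$ be the least possible $|X|$, over all $\lambda$ with $\partial\lambda=\partial\nu$. Then $w(\Omega)\le w$, and the claim gives $w(\Omega^{++})\le200\eta\,w(\Omega)$. Recall that $\eta$ is a fixed negative power of $\ell$. So, starting from the empty set, a bounded number of enlargements computes a set $\Omega$ of size $O(w)$ with $w(\Omega)=0$. By linear algebra, find $\nu'$ supported on $\Omega$ with $\partial\nu'=\partial\nu$.

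The family $\nu-\nu'$ has weight $O(w)$ and satisfies $\partial(\nu-\nu')=0$. Apply the claim to it repeatedly, with $\Omega$ empty and no checks marked. After $O(w)$ subtractions we reach zero. The sum of the subtracted measures is $\mu$.
\end{proof}

\begin{coro}\label{multi}
Let $d\ge1$, $m\ge a$ and $m+ds\le k$. Let $\nu_u$ be measures on $P_m$, indexed by the multisets $u$ of size $d$, with total weight $w=O(p^J)$. From the measures $T_{y'}\nu_{u'+y}-T_y\nu_{u'+y'}$, for $|u'|=d-1$, one can compute $\nu'$ such that $\nu_u-\nu'_u=T_u\mu$ for all $u$, where $\mu$ is a measure on $P_{m+ds}$ of weight $O(w)$.
\end{coro}
\begin{proof}
Apply \rf{lift} for each $u'$. Then $\nu_{u'+y}$ is a known measure plus $T_y\mu_{u'}$. Each $u$ contains at most $d$ multisets $u'$, so the $\mu_{u'}$ have total weight $O(w)$. If $d=1$ we are done.

Otherwise, let $|u''|=d-2$. Both $T_{y'}\mu_{u''+y}$ and $T_y\mu_{u''+y'}$ differ from $\nu_{u''+y+y'}$ by known measures. Their difference is therefore known, and induction applies to the family $\mu_{u'}$.
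\end{proof}

\end{document}
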